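\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bi}{\mathbf{i}}

\title[Ergodic actions of $\Aut(X,\mu)$]{Ergodic actions of the automorphism group of a Lebesgue space}
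\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify up to isomorphism the ergodic probability-preserving actions of the group of all automorphisms of a Lebesgue space. Each of them is the quotient of a system of independent uniform points and Gaussian tensor fields by a compact group of symmetries, and these data are unique. The proof applies the ergodic method to the dense block-diagonal symmetric group, where continuity of the limit bounds the degree of the approximating functions. As an application we describe, for every $d$, all processes on $[0,1]^d$ that have jointly exchangeable increments and are continuous in probability.

\medskip

\emph{Keywords:} ergodic action, exchangeability, joining, infinite-dimensional group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Actions of the group of measure-preserving transformations.}
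Let $X=[0,1)$ carry the Lebesgue measure $\mu$. Let $G=\Aut(X,\mu)$ be the group of invertible measure-preserving transformations modulo null sets, with the weak topology. An \emph{action} of $G$ is a continuous homomorphism $G\to\Aut(Y,P)$, where $(Y,P)$ is a standard probability space. Continuity is in fact automatic \cite{BBM}, so the actions on a nonatomic space are just the endomorphisms of the abstract group $G$. The problem solved in this paper is to list all actions of $G$.

\subsubsection{Earlier work.}
For the infinite symmetric group the analogous problem is the subject of the theorems of de Finetti, Aldous \cite{A81} and Hoover \cite{Ho}. For the infinite orthogonal group it is the subject of Kallenberg's theorem on rotatable arrays \cite{K95}. The unitary representations of $G$ were classified by Neretin \cite{Ne}, but the actions of $G$ have been described, to our knowledge, only in the following cases.

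Kallenberg treated the actions generated by a process on $[0,1]$ with exchangeable increments \cite{K73}, by an exchangeable random measure on the square \cite{K90}, and by an exchangeable process on a cube with continuous paths \cite{K95}. See \cite{A85,K05} for accounts of this theory. Carderi, Giraud and Le Ma\^itre \cite{CGL} classified the \emph{non-free} actions of ergodic full groups, a class of groups that includes $G$. Their theorem leaves out the free actions, such as the action on the Brownian bridge. We impose no condition on the action or on a generating process.

\subsection{The block-diagonal symmetric group.}
Throughout, $N$ is a power of two and $J_i=[\frac{i-1}{N},\frac iN)$ for $1\le i\le N$. The symmetric group $\fS_N$ acts on $X$ by translating these intervals. The inclusions $\fS_N\subset\fS_{2N}$ are block-diagonal embeddings, and $\fS=\bigcup_N\fS_N$ is a countable dense subgroup of $G$. Nessonov and Ngo \cite{NN} recently found the indecomposable characters of the wreath product of the circle by $\fS$. Their method is the starting point of ours.

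\subsection{Standard actions.}
All Hilbert spaces are real. Let $H\subset L^2(X,\mu)$ be the subspace of functions with mean zero, and put $H_k=H^{\otimes k}$. A \emph{tensor representation} is an orthogonal representation of $G$ isomorphic to a subrepresentation of $\bigoplus_{k\ge1}\ell^2\otimes H_k$.

A \emph{pair} $(I,\cH)$ consists of an at most countable set $I$ and a tensor representation $\cH$. The set may be empty and the representation may be zero. The \emph{standard action} $Z(I,\cH)$ is the product of the diagonal action on $X^I$ and the Gaussian action associated with $\cH$. Its $\sigma$-algebra is thus generated by independent uniform points $\tau_i$, $i\in I$, and by a copy of $\cH$ that consists of centered Gaussian variables independent of the points.

The group
\[
\Aut(I,\cH)=\Sym(I)\times O(\cH)^G
\]
acts on $Z(I,\cH)$ and commutes with $G$. Here $O(\cH)^G$ is the group of orthogonal intertwiners, and both factors carry the topology of pointwise convergence. For a compact subgroup $K$ we write $Z(I,\cH)/K$ for the factor formed by the $K$-invariant sets.

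\subsection{Main results.}

\begin{Th}\label{thm:class}
\begin{itemize}
\item[(a)] Up to isomorphism, the ergodic actions of $G$ are exactly the actions $Z(I,\cH)/K$, where $(I,\cH)$ is a pair and $K$ is a compact subgroup of $\Aut(I,\cH)$.
\item[(b)] The actions $Z(I,\cH)/K$ and $Z(I',\cH')/K'$ are isomorphic if and only if some isomorphism of pairs $(I,\cH)\to(I',\cH')$ carries $K$ onto $K'$.
\item[(c)] For an arbitrary action of $G$, almost every ergodic component of its restriction to $\fS$ extends to an action of $G$.
\end{itemize}
\end{Th}

\begin{Rem}
By Lemma \ref{lem:sw}, a tensor representation is determined by multiplicities $n_\lambda\in\{0,1,\dots,\infty\}$ indexed by the non-empty Young diagrams, and $O(\cH)^G=\prod_\lambda O(n_\lambda)$. So a complete invariant of an ergodic action consists of $\#I$, the numbers $n_\lambda$, and a conjugacy class of compact subgroups of $\Sym(I)\times\prod_\lambda O(n_\lambda)$. For example, $(\{1,\dots,n\},0)$ with $K=\Sym(n)$ gives a random $n$-point set, and $(\varnothing,H)$ with $K=\{\pm1\}$ gives the Brownian bridge up to sign.
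\end{Rem}

On the way we determine all ergodic joinings of standard actions (Theorem \ref{thm:join}).

The application concerns a real process $(\xi_t)_{t\in[0,1]^d}$ that vanishes whenever a coordinate of $t$ is zero. It has \emph{jointly exchangeable increments} if, for every $N$, the law of the array of its increments over the boxes $J_{i_1}\times\dots\times J_{i_d}$ is unchanged when one permutation is applied to all $d$ indices.

A \emph{pattern} $\mathsf p$ is a partition of $\{1,\dots,d\}$ whose blocks are distributed among two sets $\rho_0,\rho_1$ and $q\ge0$ non-empty ordered lists $\beta_1,\dots,\beta_q$. For a block $B$ put $t_B=\min_{s\in B}t_s$ and $h_B=1_{[0,t_B)}-t_B\in H$. Let $\tau_i$ be uniform points of $X$ and let $\eta_{k,j}$ be isonormal Gaussian processes on $H_k$, all of them independent $(i,j,k\in\N)$. Colons denote Wick products.

\begin{Th}\label{thm:proc}
The process $\xi$ is continuous in probability and has jointly exchangeable increments if and only if its law is a mixture of laws of processes of the form
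\begin{equation}\label{eq:proc}
\xi_t=\sum_{\mathsf p}\ \prod_{B\in\rho_0}t_B\ \sum_{i,j}\alpha_{\mathsf p}(i,j)\prod_{B\in\rho_1}h_B(\tau_{i_B})\
:\!\prod_{c=1}^{q}\eta_{|\beta_c|,j_c}\Big(\bigotimes_{B\in\beta_c}h_B\Big)\!:\,.
\end{equation}
Here $i$ runs over the injections $\rho_1\to\N$, $j$ runs over $\N^q$, and the $\alpha_{\mathsf p}$ are square-summable real arrays.
\end{Th}

No moments and no regularity of paths are assumed. For $d=1$, formula \eqref{eq:proc} is the representation of \cite{K73}: a drift, compensated jumps and a Brownian bridge.

\subsection{Methods.}
The argument of \cite[Section 3]{NN} has three parts. One approximates along the block-diagonal chain by the ergodic method of Vershik and Kerov \cite{V,VK}. One averages over elements close to the identity, so that continuity of the limit forces all but boundedly many weights to vanish. One then computes the limit directly, without branching rules. We follow this plan with orbits in place of characters. The restriction of a function to a typical $\fS_N$-orbit is viewed as a function of $N$ independent points, and continuity forces it to be close to a polynomial of bounded degree.

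Several other ideas are borrowed. Replacing a random permutation by the ranks of independent points goes back to H\'ajek \cite{Ha}. The link between stability under noise and low degree is taken from \cite{BKS}. Proposition \ref{prop:structure} is an equivariant, multivariate relative of the central limit theorems of de Jong \cite{dJ} and Nualart and Peccati \cite{NP}, and of the decompositions of polynomials in \cite{DS,HMP}. The passage from joinings to compact quotients follows Veech \cite{Ve} and Lema\'nczyk, Parreau and Thouvenot \cite{LPT}. We prove all the versions that we need.

\subsection{Contents.}
Section \ref{sect:prelim} collects facts on tensor representations and standard actions. In Section \ref{sect:sums} we compute the limits of multilinear sums in independent points. In Section \ref{sect:orbits} we show that every ergodic action is such a limit. Theorem \ref{thm:class} is proved in Section \ref{sect:class} and Theorem \ref{thm:proc} in Section \ref{sect:proc}. Section \ref{sect:disc} comments on infinite measure.

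\section{Preliminaries}\label{sect:prelim}

\subsection{Notation.}
Groups act on functions by $gF=F\circ g^{-1}$. For measurable maps $g,h\colon X\to X$ put $\dist(g,h)=\int|g(x)-h(x)|\,d\mu(x)$. On $G$ this metric is right-invariant and defines the weak topology.

Let $\cD$ be the space of dyadic step functions. Let $E_m$ be the conditional expectation onto the functions that are constant on the dyadic intervals of length $2^{-m}$, and put $H^{(m)}=E_mH$. The Rademacher functions are $r_1,r_2,\dots$. A \emph{simple tensor} is a product $f_1\otimes\dots\otimes f_k$ with $f_s\in\cD\cap H$. The group permuting $k$ tensor factors is denoted by $S_k$.

We realize the restriction of an action to $\fS$ by Borel transformations. Conversely, call a probability-preserving action of $\fS$ \emph{continuous} if it is continuous for the topology induced from $G$. Such an action extends uniquely to $G$, because $\Aut(Y,P)$ is Polish. We may therefore take joinings and ergodic decompositions with respect to the countable group $\fS$.

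A joining $\lambda$ of two continuous actions is continuous, as one sees by testing on products of bounded functions. It is determined by its \emph{Markov operator} $M$, defined by $\langle MF,F'\rangle=\int F\otimes F'\,d\lambda$.

\subsection{Intertwiners of tensor powers.}
The following form of Schur--Weyl duality is known, see \cite{Ne}. We recall the short proof.

\begin{Lm}\label{lem:sw}
Let $\cA$ be a Hilbert space with the trivial action, let $k\ge1$ and $l\ge0$, and let $T\colon H_k\to\cA\otimes H_l$ be a bounded intertwiner. If $l\ne k$, then $T=0$. If $l=k$, then $Tf=\sum_{\pi\in S_k}a_\pi\otimes\pi f$ for some $a_\pi\in\cA$.
\end{Lm}

\begin{proof}
Suppose first that $\cA=\R$. Let $B$ be an operator on $H^{(m)}$, extended by zero. If $B$ is small, then $E_0+B$ has a non-negative doubly stochastic kernel. By cutting and rearranging intervals we find, for each $n\ge m$, an element $g_n\in G$ with $E_ng_nE_n=E_0+B$. Then $g_n\to B$ weakly on $H$, and hence $TB^{\otimes k}=B^{\otimes l}T$.

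If $l\ne k$, we take $B=tE_m|_H$ and vary $t$. This shows that $T$ vanishes on $(H^{(m)})^{\otimes k}$ for every $m$. If $l=k$, the relation holds for all $B$ by homogeneity. By classical Schur--Weyl duality, $T=\sum c_\pi\pi$ on $(H^{(m)})^{\otimes k}$. For large $m$ the coefficients are unique, so they do not depend on $m$.

For general $\cA$, expand $T$ in an orthonormal basis of $\cA$. The coefficients are square-summable, since the sum of their squares is $\|T(r_1\otimes\dots\otimes r_k)\|^2$.
\end{proof}

\subsection{Second quantization.}\label{sect:fock}
Let $Z=Z(I,\cH)$ and $\cV=(\ell^2(I)\otimes H)\oplus\cH$. The Hoeffding and Wiener--It\^o decompositions (see \cite{Ja}) identify $L^2(Z)$ with a closed subspace of the symmetric Fock space of $\cV$. For distinct $i_1,\dots,i_p$, the function $f_1(\tau_{i_1})\cdots f_p(\tau_{i_p}):\!v_1\cdots v_q\!:$ corresponds to the symmetric product of the vectors $\delta_{i_s}\otimes f_s$ and $v_c\in\cH$. In particular, the orthogonal complement of the constants is a tensor representation. By Lemma \ref{lem:sw} it has no non-zero invariant vector, so $Z$ is ergodic.

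A \emph{contraction} $T=(\theta,C)\colon(I,\cH)\to(I',\cH')$ consists of a partial injection $\theta$ from $I$ to $I'$ and an intertwiner $C\colon\cH\to\cH'$ of norm at most one. We regard $\theta$ as a partial isometry $\ell^2(I)\to\ell^2(I')$. The contractions then form a compact set in the weak operator topology. The tensor powers of $(\theta\otimes1)\oplus C$ define an operator
\[
\Gamma(T)\colon L^2(Z(I,\cH))\to L^2(Z(I',\cH'))
\]
of norm one. The map $\Gamma$ is injective and weakly continuous, and it respects products and adjoints. If $\theta$ is a bijection and $C$ is orthogonal, we call $T$ an \emph{isomorphism of pairs}; then $\Gamma(T)$ is an isomorphism of actions.

Suppose that two standard actions are realized on one probability space in the following way:
\begin{itemize}
\item[$(*)$] the space $\cH+\cH'$ is Gaussian and independent of all the points, and the points are independent apart from coincidences $\tau_i=\tau'_{\theta(i)}$.
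\end{itemize}
The Markov operator of this joining is $\Gamma(\theta,C)$, where $C$ is the orthogonal projection from $\cH$ to $\cH'$. Every contraction arises in this way. Such a joining is itself a standard action, and hence is ergodic.

\section{Limits of multilinear sums}\label{sect:sums}

\subsection{Auxiliary lemmas.}
Let $\Xi=X^\N$, with coordinates $\tau_i$ and the diagonal action. Let $\ell_k$ be the space of finitely supported functions on $\N^k$ that vanish on tuples with a repeated entry, with the $\ell^2$-norm. Put $\ell_0=\R$. For any finitely supported $a$ we write $a^\circ$ for its projection to $\ell_k$. For $a\in\ell_k$ and $f\in H_k$ define
\[
W(a,f)=\sum_{i\in\N^k}a(i)f(\tau_{i_1},\dots,\tau_{i_k}).
\]
Sums of different orders $k$ are orthogonal. For equal orders,
\begin{equation}\label{eq:inner}
\langle W(a,f),W(b,h)\rangle=\sum_{\pi\in S_k}\langle\pi a,b\rangle\langle\pi f,h\rangle .
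\end{equation}
Also $W(\pi a,\pi f)=W(a,f)$ and $gW(a,f)=W(a,gf)$.

Suppose that the arguments of an array $a$ are split into three possibly empty groups $(w,z,u)$, and those of $b$ into groups $(w,z,v)$. The corresponding \emph{merger} is
\[
(a*b)(z,u,v)=\sum_wa(w,z,u)\,b(w,z,v).
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:merge}
\|a*b\|^2\le\sum_z\|a(\cdot,z,\cdot)\|^2\,\|b(\cdot,z,\cdot)\|^2\le\|a\|^2\|b\|^2 .
\end{equation}

\begin{Lm}\label{lem:product}
Let $f\in H_k$ and $h\in H_l$ be simple tensors, and let $a\in\ell_k$, $b\in\ell_l$. Then
\[
W(a,f)W(b,h)=W\big((a\otimes b)^\circ,f\otimes h\big)+\sum W\big((a*b)^\circ,e\big).
\]
The last sum is finite. It runs over mergers of order less than $k+l$ and simple tensors $e$ (scalars in order zero) that do not depend on $a$ and $b$. Consequently $\|W(a,f)\|_p\le c(p,f)\|a\|$ for all $p<\infty$.
\end{Lm}

\begin{proof}
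Split the double sum over $i$ and $j$ according to the set of coincidences $i_s=j_t$. The terms without coincidences give the first summand. At each coincidence write $f_sh_t$ as a constant plus an element of $\cD\cap H$, and expand. Let $w$ be the indices at which the constant is chosen, and $z$ the other common indices. The sum over $w$ is unrestricted, because $a$ and $b$ vanish when an entry repeats. It therefore produces $(a*b)^\circ$.

For even $p$, iterate the formula, take expectations and use \eqref{eq:merge}. This gives the moment bound.
\end{proof}

\subsection{The limit space.}
Fix a free ultrafilter $\cU$ on $\N$. In this section all limits are taken along $\cU$. Let $\Xi^*$ be the ultrapower (Loeb space) of the probability space $\Xi$. A sequence of random variables $\Phi_n$ on $\Xi$ that is tight along $\cU$ defines a random variable $[\Phi_n]$ on $\Xi^*$. Joint laws of such variables are the limits of the joint laws. Moments also pass to the limit if the sequences are bounded in every $L^p$. The group $\fS$ acts on $\Xi^*$ termwise.

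Let $\mathbb I$ be the ultrapower of the set $\N$. Each $\bi=(i_n)\in\mathbb I$ gives a uniform point $\tau_\bi=[\tau_{i_n}]$. Let $\cA_k$ be the Hilbert space ultrapower of $\ell_k$. For $\ba=(a_n)\in\cA_k$ and a simple tensor $f$, put $W(\ba,f)=[W(a_n,f)]$. By Lemma \ref{lem:product}, formula \eqref{eq:inner} passes to the limit. We use it to extend $W(\ba,\cdot)$ to $H_k$.

Let $\cL\subset L^2(\Xi^*)$ be the closed span of the constants and all the $W(\ba,f)$. By \eqref{eq:inner}, the map $W(\ba,f)\mapsto k!^{-1/2}\sum_\pi\pi\ba\otimes\pi f$ gives an equivariant isometry
\[
\cL\simeq\R\oplus\bigoplus_{k\ge1}(\cA_k\otimes H_k)^{S_k}.
\]
Hence the action of $\fS$ on $\cL$ is continuous. Moreover, Lemma \ref{lem:sw} shows that
\begin{equation}\label{eq:allmaps}
\text{every bounded intertwiner $H_k\to\cL$ equals $W(\ba,\cdot)$ for some $\ba\in\cA_k$.}
\end{equation}

For a non-empty proper subset $R$ of $\{1,\dots,k\}$, let $\|a\|_R$ be the operator norm of $a$ viewed as a matrix whose rows are indexed by $\N^R$ and whose columns are indexed by the other arguments.

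\begin{Def}
An element $\ba\in\cA_1$ is \emph{primitive} if $\lim\|a_n\|_\infty=0$. For $k\ge2$, an element $\ba\in\cA_k$ is \emph{primitive} if $\lim\|a_n\|_R=0$ for all $R$. We denote by $\cP\subset\cL$ the closed span of all the $W(\ba,f)$ with $\ba$ primitive.
\end{Def}

If $\ba$ is primitive, then the slices of $a_n$ obtained by fixing one argument tend to zero in norm, uniformly in the value of that argument.

\subsection{Calculation of limits.}

\begin{Prop}\label{prop:structure}
The space $\cP$ consists of centered Gaussian variables. The points $\tau_\bi$, $\bi\in\mathbb I$, are independent of each other and of $\cP$. Every element of $\cL$ is measurable with respect to $\cP$ and these points.
\end{Prop}

\begin{proof}
\textbf{Step 1.} \emph{Let $(a_n)$ and $(b_n)$ be primitive. If a merger has positive order, and $w$ or $z$ is non-empty, then $\lim\|a_n*b_n\|=0$.}

If $z$ is non-empty, use the first inequality in \eqref{eq:merge} and the smallness of slices. Otherwise $w$ is non-empty and, say, $u$ is non-empty. Then $a_n*b_n$ is a product of two matrices. Its norm is at most $\|a_n\|_R\|b_n\|$, where $R$ is the set of positions of $u$.

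\medskip\noindent
\textbf{Step 2.} \emph{The space $\cP$ is Gaussian.}

Take primitive elements $\ba^1,\dots,\ba^p$ and simple tensors $f^q=\bigotimes_sf^q_s$. Let $Q$ be a partition of the set of all positions $(q,s)$. Let $\Sigma_n(Q)$ be the sum of $\prod_qa^q_n$ over the assignments of indices that are constant on the blocks of $Q$. Let $\Sigma'_n(Q)$ be the part of this sum in which different blocks receive different indices. Then
\[
\E\prod_qW(a^q_n,f^q)=\sum_Q\Sigma_n'(Q)\prod_{B\in Q}\int\prod_{(q,s)\in B}f^q_s\,d\mu .
\]
Only partitions without singletons contribute, because the $f^q_s$ have mean zero.

Call $Q$ a \emph{pairing} if the $p$ arrays can be matched in pairs so that every block consists of one position from each of two matched arrays. We claim that $\lim\Sigma_n(Q)=0$ if $Q$ has no singletons and is not a pairing.

If a block contains two positions of one array, then $\Sigma_n(Q)=0$. Otherwise, join two arrays by an edge when they share a block. Some connected component of this graph contains at least three arrays. Merge two adjacent arrays of that component, summing over the indices that occur in no other array. The merger has positive order, so it tends to zero by Step 1. Every remaining index still occurs in at least two arrays, so we can continue to merge in the same way until only the number $\Sigma_n(Q)$ is left. By \eqref{eq:merge}, the claim follows.

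If $Q$ has no singletons, then every strictly coarser partition has a block of size at least four and is not a pairing. M\"obius inversion therefore gives $\lim(\Sigma_n'(Q)-\Sigma_n(Q))=0$. So only pairings survive in the limit. By \eqref{eq:inner}, their total contribution is the sum, over all matchings of $\{1,\dots,p\}$, of the products of covariances. This is Wick's formula. Since Gaussian laws are determined by their moments and are closed under $L^2$-limits, $\cP$ is Gaussian.

\medskip\noindent
\textbf{Step 3.} \emph{Independence.}

Let $\bi^1,\dots,\bi^p\in\mathbb I$ be distinct. The indices $i^1_n,\dots,i^p_n$ are distinct for $\cU$-almost all $n$. If $\ba$ is primitive, then deleting from $a_n$ all entries that involve these indices does not change the class $\ba$. After the deletion, all the sums $W(a_n,f)$ are jointly independent of $\tau_{i^1_n},\dots,\tau_{i^p_n}$. Independence passes to the limit.

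\medskip\noindent
\textbf{Step 4.} \emph{Measurability.}

We argue by induction on the order $k$. An element of $\cA_1$ that is orthogonal to all the classes $\delta_\bi=(\delta_{i_n})$ is primitive: choose $i_n$ to maximize $|a_n|$. So the primitive elements and the $\delta_\bi$ span a dense subspace of $\cA_1$. Since $W(\delta_\bi,f)=f(\tau_\bi)$, this settles $k=1$.

For $k\ge2$, call $\big(\pi(b_n\otimes c_n)^\circ\big)$ \emph{decomposable} if $\pi\in S_k$ and $(b_n)$, $(c_n)$ are bounded sequences in $\ell_l$, $\ell_{k-l}$ with $0<l<k$. An element orthogonal to all decomposable ones is primitive: choose unit vectors $b_n,c_n$ that attain $\|a_n\|_R$. So the primitive and the decomposable elements span a dense subspace of $\cA_k$. If $\ba$ is decomposable and $f$ is simple, then Lemma \ref{lem:product} expresses $W(\ba,f)$ as a polynomial in sums of smaller order. These are measurable by the induction hypothesis.
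\end{proof}

\section{Limits of orbits of $\fS_N$}\label{sect:orbits}

\subsection{Ranks.}
For $\tau=(\tau_1,\dots,\tau_N)\in X^N$, let $\sigma_\tau\in\fS_N$ be the permutation that sends $i$ to the rank of $\tau_i$. It is uniformly distributed on $\fS_N$. Let $\hat\tau\colon X\to X$ be the step function equal to $\tau_i$ on $J_i$.

\begin{Lm}\label{lem:rank}
We have $\E\dist(\sigma_\tau,\hat\tau)\le3N^{-1/2}$. Moreover, $\E\|\phi\circ\sigma_\tau-\phi\circ\hat\tau\|_1\to0$ as $N\to\infty$ for every $\phi\in L^1(X)$.
\end{Lm}

\begin{proof}
Given $\tau_i=t$, the variable $\sigma_\tau(i)-1$ is binomial with parameters $N-1$ and $t$. So for $x\in J_i$ the mean of $|\sigma_\tau(x)-t|$ is at most $2/N+1/(2\sqrt N)$. This gives the first assertion, and also the second one for Lipschitz $\phi$. For uniform $x$, both $\sigma_\tau(x)$ and $\hat\tau(x)$ are uniform, so the general case follows by approximation in $L^1$.
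\end{proof}

\subsection{The approximation theorem.}
Let $(Y,P)$ be an action of $G$, and let $P_y$ be the $\fS$-ergodic component of $y\in Y$. For a Borel function $F$ on $Y$, define a function on $\Xi$ by
\[
F_{N,y}(\tau)=F(\sigma_\tau y),\qquad \sigma_\tau=\sigma_{(\tau_1,\dots,\tau_N)} .
\]
By an \emph{embedding} into $\Xi^*$ we mean an $\fS$-equivariant measure-preserving homomorphism of measure algebras. It acts on random variables and preserves their joint laws.

\begin{Prop}\label{prop:approx}
Let $\mathcal F$ be a countable family of bounded Borel functions on $Y$, and let $\mathbf N$ be an infinite set of powers of two. For almost every $y$ there are numbers $N_1<N_2<\dots$ in $\mathbf N$ and an embedding $\iota$ of $(Y,P_y)$ into $\Xi^*$ such that
\[
\iota\big(L^2(Y,P_y)\big)\subset\cL\qquad\text{and}\qquad\iota(F)=[F_{N_n,y}]\ \text{ for }F\in\mathcal F .
\]
\end{Prop}

\begin{proof}
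Enlarge $\mathcal F=\{F_1,F_2,\dots\}$ to a countable $\fS$-invariant unital $\mathbb Q$-algebra that generates the Borel $\sigma$-algebra. For $F\in\mathcal F$ put
\[
\omega_F(t)=\sup\big\{\|F\circ g-F\|_2^2:\ g\in\fS,\ \dist(g,1)\le\sqrt t\,\big\}+4\|F\|_\infty^2\sqrt t .
\]
By continuity of the action, $\omega_F(t)\to0$ as $t\to0$. Let $g,h$ be random elements of $\fS$ with $\E\dist(g,h)\le t$. Right invariance of the metric and Markov's inequality give
\begin{equation}\label{eq:modulus}
\int\E\,|F(gy)-F(hy)|^2\,dP(y)\le\omega_F(t).
\end{equation}

\medskip\noindent
\textbf{Step 1.} \emph{For almost every $y$ we have $\E F_{N,y}\to\int F\,dP_y$ for all $F\in\mathcal F$.}

Indeed, $\E F_{N,y}$ is the average of $F$ over the $\fS_N$-orbit of $y$, and the reverse martingale theorem applies.

\medskip\noindent
\textbf{Step 2.} \emph{After thinning $\mathbf N$, for almost every $y$ we have $\|F_{N,y}\circ g-(F\circ g)_{N,y}\|_2\to0$ along $\mathbf N$ for all $F\in\mathcal F$ and $g\in\fS$.}

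The two functions are $F(\sigma_{g\tau}y)$ and $F(g\sigma_\tau y)$. We have $\widehat{g\tau}=g\circ\hat\tau$. Lemma \ref{lem:rank}, applied with $\phi=g$, therefore shows that $\E\dist(\sigma_{g\tau},g\sigma_\tau)\to0$. By \eqref{eq:modulus}, the squared norm tends to zero in $L^1(P)$. Now pass to a diagonal subsequence.

\medskip\noindent
\textbf{Step 3.} \emph{Let $\Pi_m$ be the projection of $L^2(\Xi)$ onto the closed span of the $W(a,f)$ with $0\le k\le m$ and $f\in(H^{(m)})^{\otimes k}$. Then}
\begin{equation}\label{eq:degree}
\int\|F_{N,y}-\Pi_mF_{N,y}\|_2^2\,dP(y)\le\omega_F\big(2/m+6N^{-1/2}\big).
\end{equation}

Perturb the coordinates of $\tau$ independently. With probability $1-1/m$, choose $\tau_i'$ uniformly in the dyadic interval of length $2^{-m}$ that contains $\tau_i$. Otherwise choose it uniformly in $X$. Then $\tau'$ has the same law as $\tau$, and $\E|\tau_i-\tau_i'|\le2/m$. By Lemma \ref{lem:rank},
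\[
\E\dist(\sigma_\tau,\sigma_{\tau'})\le2/m+6N^{-1/2}.
\]

The transition operator $B$ of this perturbation is the tensor power of $(1-\frac1m)E_m+\frac1mE_0$. It multiplies $W(a,f)$ by $(1-\frac1m)^k$ when $f\in(H^{(m)})^{\otimes k}$, and it vanishes on the orthogonal complement of all such sums. Since $(1-\frac1m)^k\le\frac12$ for $k>m$, we get $1-B\ge\frac12(1-\Pi_m)$. Hence every $\Phi\in L^2(X^N)$ satisfies
\[
\|\Phi-\Pi_m\Phi\|_2^2\le2\langle(1-B)\Phi,\Phi\rangle=\E\,|\Phi(\tau)-\Phi(\tau')|^2 .
\]
Take $\Phi=F_{N,y}$ and apply \eqref{eq:modulus}.

\medskip\noindent
\textbf{Step 4.} \emph{Construction of $\iota$.}

For $j,r\ge1$ choose $m(j,r)$ so that $\omega_{F_j}(3/m(j,r))\le2^{-j-2r}$. Put
\[
D_N(y)=\sum 2^r\big\|(1-\Pi_{m(j,r)})(F_j)_{N,y}\big\|_2^2,
\]
where the sum is over the $(j,r)$ with $6N^{-1/2}\le1/m(j,r)$. By \eqref{eq:degree}, $\int D_N\,dP\le1$. By Fatou's lemma, for almost every $y$ there is an increasing sequence $N_n$ in $\mathbf N$ with $c=\sup_nD_{N_n}(y)<\infty$.

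Fix such a point $y$ for which Steps 1 and 2 also hold, and put $\iota(F)=[F_{N_n,y}]$. This is a homomorphism of algebras. It preserves expectations by Step 1 and is equivariant by Step 2. Joint laws of bounded variables are determined by their moments, so $\iota$ extends to an embedding of $(Y,P_y)$.

Finally, $\Pi_mF_{N_n,y}$ is a finite sum of terms $W(a_{e,n},e)$, where $e$ runs over fixed orthonormal bases of simple tensors in the spaces $(H^{(m)})^{\otimes k}$, $k\le m$. If the $a_{e,n}$ are taken to be supported on increasing tuples, then $\|a_{e,n}\|\le\|F\|_\infty$. So $[\Pi_mF_{N_n,y}]\in\cL$. The squared distance from $\iota(F_j)$ to $\cL$ is therefore at most $c\,2^{-r}$ for every $r$, that is, $\iota(F_j)\in\cL$. The span of $\mathcal F$ is dense in $L^2(Y,P_y)$, which completes the proof.
\end{proof}

\section{Classification of ergodic actions}\label{sect:class}

\subsection{Joinings.}
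We first show that points and Gaussian fields can be recognized inside $\cL$.

\begin{Lm}\label{lem:rigid}
Let $\iota$ be an embedding of $Z=Z(I,\cH)$ into $\Xi^*$ with $\iota(L^2(Z))\subset\cL$. Then each $\iota(\tau_i)$ is one of the points $\tau_\bi$, and $\iota(\cH)\subset\cP$.
\end{Lm}

\begin{proof}
For $\ba\in\cA_1$ the sum $W(a_n,r_1)$ is a weighted sum of independent signs, so
\begin{equation}\label{eq:fourth}
\E\,W(\ba,r_1)^4=3\|\ba\|^4-2\lim\sum_ia_n(i)^4 .
\end{equation}

Fix $i\in I$. By \eqref{eq:allmaps} there is a unit vector $\ba\in\cA_1$ with $\iota(f(\tau_i))=W(\ba,f)$ for all $f\in H$. The left side of \eqref{eq:fourth} then equals $1$. This forces $\lim\|a_n\|_\infty=1$, so $\ba=\pm\delta_\bi$ for some $\bi$. Comparing third moments for a function with $\int f^3\,d\mu\ne0$ shows that the sign is plus. Hence $\iota(\tau_i)=\tau_\bi$.

The space $\cH$ is the closed span of the images of bounded intertwiners $H_k\to\cH$. By \eqref{eq:allmaps}, it remains to prove that $\ba\in\cA_k$ is primitive whenever the variables $W(\ba,f)$, $f\in H_k$, are jointly Gaussian. For $k=1$ this follows from \eqref{eq:fourth}.

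Let $k\ge2$ and fix $R$. For $\alpha,\beta\in\{0,1\}$, let $f^{\alpha\beta}$ be the simple tensor whose $s$-th factor is $r_{s+\alpha k}$ for $s\in R$ and $r_{s+\beta k}$ for $s\notin R$. By \eqref{eq:inner}, the four variables $W(\ba,f^{\alpha\beta})$ are orthogonal. Being jointly Gaussian, they are independent, so their product has mean zero.

On the other hand, the signs $r_s(\tau_i)$ are independent for all $s$ and $i$, and each Rademacher function used occurs in exactly two of the four tensors. Let $A_n$ be the matrix of $a_n$ that corresponds to $R$. Then
\begin{align*}
\E\prod_{\alpha,\beta}W(a_n,f^{\alpha\beta})&=\sum_{u,u',v,v'}A_n(u,v)A_n(u,v')A_n(u',v')A_n(u',v)\\
&=\Tr\big((A_nA_n^*)^2\big)\ge\|a_n\|_R^4 .
\end{align*}
Hence $\lim\|a_n\|_R=0$.
\end{proof}

\begin{Th}\label{thm:join}
The ergodic joinings of two standard actions are exactly the joinings $(*)$. In other words, their Markov operators are the operators $\Gamma(T)$, where $T$ is a contraction of pairs.
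\end{Th}

\begin{proof}
An ergodic joining is an ergodic action of $G$. By Proposition \ref{prop:approx} it embeds into $\Xi^*$, with its $L^2$-space inside $\cL$. Apply Lemma \ref{lem:rigid} to both marginals. Proposition \ref{prop:structure} then gives $(*)$. The converse was noted in Section \ref{sect:fock}.
\end{proof}

\subsection{Factors of standard actions.}
A \emph{subpair} of $(I,\cH)$ consists of a subset of $I$ and a subrepresentation of $\cH$. Let $Y$ be a factor of $Z(I,\cH)$, and let $E_Y$ be the conditional expectation onto it. We call the pair \emph{minimal} for $Y$ if $Y$ is not measurable with respect to any proper subpair.

For closed subspaces $\cV_\alpha$ of a Hilbert space we have $\bigcap_\alpha\cV_\alpha^{\otimes n}=(\bigcap_\alpha\cV_\alpha)^{\otimes n}$. By the Fock space description of $L^2(Z)$, the intersection of all subpairs with respect to which $Y$ is measurable again has this property. So we can always pass to a minimal pair.

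\begin{Lm}\label{lem:lift}
Let $Y,Y'$ be factors of standard actions whose pairs are minimal for them. Let $\Phi\colon L^2(Y)\to L^2(Y')$ come from an isomorphism of actions.
\begin{itemize}
\item[(a)] Every contraction $T$ such that $\Gamma(T)$ extends $\Phi$ is an isomorphism of pairs.
\item[(b)] The operator $\Phi E_Y$ is a weak integral $\int\Gamma(T_t)\,dt$, over a probability space, of operators $\Gamma(T_t)$ that extend $\Phi$.
\end{itemize}
\end{Lm}

\begin{proof}
(a) The operator $\Gamma(T)$ is isometric on $L^2(Y)$, so $\Gamma(T^*T)$ fixes $L^2(Y)$ pointwise. The powers of $T^*T$ converge to the projection onto the subpair $(\operatorname{dom}\theta,\ker(1-C^*C))$. Hence $Y$ is measurable with respect to this subpair, and $T^*T=1$ by minimality. Since $\Gamma(T^*)$ extends $\Phi^{-1}$, we also have $TT^*=1$.

(b) The operator $\Phi E_Y$ is the Markov operator of the relatively independent joining over the common factor. Standard actions are ergodic, so almost every ergodic component of this joining is again a joining. Theorem \ref{thm:join} gives the integral formula. For $F\in L^2(Y)$ we obtain $\|F\|^2=\int\langle\Gamma(T_t)F,\Phi F\rangle\,dt$, which forces $\Gamma(T_t)F=\Phi F$ for almost every $t$. By separability, one exceptional set serves for all $F$.
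\end{proof}

\subsection{Proof of the classification.}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Part (c) follows from Proposition \ref{prop:approx}, because $\fS$ acts continuously on $\cL$.

\medskip\noindent
\textbf{Step 1.} \emph{Every ergodic action $Y$ is a factor of a standard action.}

Embed $L^2(Y)$ into $\cL$ by Proposition \ref{prop:approx}. Its image is separable. By Proposition \ref{prop:structure}, the image is measurable with respect to a countable set $I$ of points $\tau_\bi$ and the closed span $\cH$ of countably many spaces $W(\ba,H_k)$ with $\ba$ primitive. The space $\cH$ is the closure of the range of a bounded intertwiner defined on a countable sum of spaces $H_k$. By polar decomposition it is a tensor representation. By Proposition \ref{prop:structure} again, $I$ and $\cH$ generate a copy of $Z(I,\cH)$.

\medskip\noindent
\textbf{Step 2.} \emph{The compact group.}

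Pass to a pair that is minimal for $Y$, and put $Z=Z(I,\cH)$. Let $K$ be the set of contractions $T$ of this pair such that $\Gamma(T)$ fixes $L^2(Y)$ pointwise. It is weakly compact and is closed under products and adjoints. By Lemma \ref{lem:lift}(a) it consists of isomorphisms. On isomorphisms the weak topology coincides with the topology of $\Aut(I,\cH)$, so $K$ is a compact subgroup.

By definition $L^2(Y)\subset L^2(Z)^K$. Conversely, Lemma \ref{lem:lift}(b) with $\Phi=\mathrm{id}$ shows that $E_Y$ fixes every $K$-invariant function. Hence $Y=Z/K$. Factors of ergodic actions are ergodic, so part (a) is proved.

\medskip\noindent
\textbf{Step 3.} \emph{For any compact $K\subset\Aut(I,\cH)$, the pair $(I,\cH)$ is minimal for $Z(I,\cH)/K$.}

The orbits of $K$ on $I$ are finite. For an orbit $O$ and $0\ne f\in H$, the invariant function $\sum_{i\in O}f(\tau_i)$ depends on every point $\tau_i$ with $i\in O$.

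The space $\cH$ is a direct sum of finite-dimensional $K$-invariant subspaces $V$. If $v_1,\dots,v_p$ is an orthonormal basis of $V$, then $\sum_c(v_c^2-1)$ is $K$-invariant. It corresponds to the tensor $\sum_cv_c\otimes v_c$, so it is measurable with respect to a subpair only if that subpair contains $V$.

\medskip\noindent
\textbf{Step 4.} \emph{Uniqueness.}

Let $\Phi$ be an isomorphism from $Z/K$ to $Z'/K'$. By Step 3 and Lemma \ref{lem:lift}, it extends to $\Gamma(T)$ for an isomorphism of pairs $T$. Then $\Gamma(T)$ conjugates the projection onto the $K$-invariants to the projection onto the $K'$-invariants. In terms of Haar measures,
\[
\int_K\Gamma(TkT^{-1})\,dk=\int_{K'}\Gamma(k')\,dk' .
\]
Both sides are ergodic decompositions of the same self-joining of $Z'$. The ergodic decomposition is unique, and $\Gamma$ is continuous and injective. Hence the Haar measures of $TKT^{-1}$ and $K'$ coincide, and so do their supports. The converse implication in (b) is clear.
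\end{proof}

\section{An application: processes with exchangeable increments}\label{sect:proc}

\begin{proof}[Proof of Theorem \ref{thm:proc}]
Each term of \eqref{eq:proc} is a bounded equivariant linear function of a tensor product of the $h_B$, multiplied by some of the $t_B$. So the process \eqref{eq:proc} is continuous in $L^2$ and has jointly exchangeable increments. Mixtures inherit continuity in probability and exchangeability.

Conversely, let $\xi$ have these two properties. Its increments over dyadic boxes define a random linear functional $f\mapsto\xi(f)$ on $\cD^{\otimes d}$. Let $Y$ be the space of all linear functionals on $\cD^{\otimes d}$, with the law $P$ of $\xi$. The group $\fS$ acts by $(gy)(f)=y(f\circ g)$, where $g$ is applied to every variable, and it preserves $P$. We identify sets with their indicators.

\medskip\noindent
\textbf{Step 1.} \emph{For finite unions $A_s$ of dyadic intervals, $\xi(A_1\times\dots\times A_d)\to0$ in probability, uniformly as $\min_s\mu(A_s)\to0$.}

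Some element of $\fS$ maps all atoms of the algebra generated by $A_1,\dots,A_d$ onto intervals. So our variable has the law of a sum of at most $2^{d^2}$ increments over boxes with a short side. These are small, because $\xi$ is uniformly continuous in probability on the cube.

By telescoping, $\xi(A_1\times\dots\times A_d)$ changes little in probability when each $A_s$ is changed on a set of small measure. In particular, the action of $\fS$ on $(Y,P)$ is continuous.

\medskip\noindent
\textbf{Step 2.} \emph{Approximation by polynomials.}

For $f\in\cD^{\otimes d}$ put
\[
\xi_{N,y}(f)=y(f\circ\hat\tau)=\sum_{i\in\{1,\dots,N\}^d}y(J_{i_1}\times\dots\times J_{i_d})\,f(\tau_{i_1},\dots,\tau_{i_d}).
\]
By Step 1 and Lemma \ref{lem:rank}, the difference $y(f\circ\hat\tau)-y(f\circ\sigma_\tau)$ tends to zero in probability with respect to $(y,\tau)$. Choose $\mathbf N$ so that, for almost every $y$ and all $f$, it tends to zero in probability with respect to $\tau$. This is possible because $\cD^{\otimes d}$ has countable dimension.

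Apply Proposition \ref{prop:approx}, with $\mathcal F$ containing $\arctan\xi(f)$ for all dyadic boxes $f$. We find that, for almost every $y$, the sequences $\xi_{N_n,y}(f)$ are tight along $\cU$ and
\[
\iota(\xi(f))=[\xi_{N_n,y}(f)]\qquad\text{for all }f\in\cD^{\otimes d}.
\]

\medskip\noindent
\textbf{Step 3.} \emph{The coefficients are bounded.}

Let $\rho$ be a partition of $\{1,\dots,d\}$, and let $f_\rho\in L^2(X^\rho)$ be the restriction of $f$ to the corresponding diagonal. For $\beta\subset\rho$, let $f_{\rho,\beta}\in H^{\otimes\beta}$ be obtained from $f_\rho$ by integrating out the variables outside $\beta$ and centering in the others. Grouping the tuples $i$ by their coincidences, we get
\[
\xi_{N_n,y}(f)=\sum_{\rho,\beta}W(a_n^{\rho,\beta},f_{\rho,\beta}),
\]
where the arrays $a_n^{\rho,\beta}$ do not depend on $f$.

The Lebesgue measures on the different diagonals are mutually singular, and $\cD^{\otimes d}$ is dense in the $L^2$-space of their sum. Hence the map $f\mapsto(f_{\rho,\beta})$ has dense range in $\bigoplus_{\rho,\beta}H^{\otimes\beta}$.

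Suppose that $\kappa_n=\max_{\rho,\beta}\|a_n^{\rho,\beta}\|$ tends to infinity along $\cU$. The classes $\mathbf b^{\rho,\beta}=(a_n^{\rho,\beta}/\kappa_n)$ are not all zero. By tightness, $\sum W(\mathbf b^{\rho,\beta},f_{\rho,\beta})=0$ for all $f$. By density, each map $W(\mathbf b^{\rho,\beta},\cdot)$ vanishes. This is impossible, since $\|W(\mathbf b,r_1\otimes\dots\otimes r_k)\|=\|\mathbf b\|$. So the arrays define elements $\ba^{\rho,\beta}$ of the ultrapowers, and
\begin{equation}\label{eq:fields}
\iota(\xi(f))=\sum_{\rho,\beta}W(\ba^{\rho,\beta},f_{\rho,\beta}).
\end{equation}

\medskip\noindent
\textbf{Step 4.} \emph{The final formula.}

As in Step 1 of the proof of Theorem \ref{thm:class}, the finitely many maps $W(\ba^{\rho,\beta},\cdot)$ take values in the $L^2$-space of one standard action. That action is a factor of $Z_\infty=Z(\N,\bigoplus_k\ell^2\otimes H_k)$, which is generated by the $\tau_i$ and the $\eta_{k,j}$.

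The space $L^2(Z_\infty)$ lies in $\bigoplus_p\cV^{\otimes p}$. Here $\cV^{\otimes p}$ is a direct sum of spaces $\ell^2(\N^p)\otimes H_l$, one for each way of labelling the $p$ factors as a point or as a Gaussian field of some order. Only finitely many of these summands have $l=|\beta|$. Apply Lemma \ref{lem:sw} to each summand and project back to $L^2(Z_\infty)$. We find that $W(\ba^{\rho,\beta},\cdot)$ is a finite sum of terms, each of which distributes the blocks of $\beta$ among distinct points and a Wick product of Gaussian fields, with square-summable coefficients.

For $f=1_{[0,t_1)\times\dots\times[0,t_d)}$ we have $f_{\rho,\beta}=\prod_{B\notin\beta}t_B\cdot\bigotimes_{B\in\beta}h_B$. So \eqref{eq:fields} becomes \eqref{eq:proc}. Thus almost every $P_y$ is the law of a process \eqref{eq:proc} at dyadic $t$. Since $P=\int P_y\,dP(y)$, continuity in probability extends the conclusion to all $t$.
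\end{proof}

\section{Discussion of the case of infinite measure}\label{sect:disc}

Our results do not cover the group of measure-preserving transformations of the half-line. If one approximates the half-line by long intervals, a fixed set contains a vanishing proportion of the points $\tau_i$, and the moment bound of Lemma \ref{lem:product} is no longer uniform. New actions do appear. Poisson processes replace the independent points, and tuples of points can carry additional randomness, as in Kallenberg's description of exchangeable random measures on a quadrant \cite{K90}. We do not know a complete description of the actions in that case.

\end{document}
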